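# Hearing the existence of a Birkhoff canonical form: perturbed harmonic oscillators in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guillemin, Uribe and Wang proved that a perturbation of the two-dimensional harmonic oscillator with perfect Morse averaged symbol has a quantum Birkhoff canonical form, and that the spectrum determines this form. In dimension three and higher the averaged system need not be integrable. We prove, in every dimension, that any perturbation with the low-energy spectrum of a generic canonical form is conjugate to that form by a unitary Fourier integral operator, on an $\hbar$-independent neighbourhood of the origin. Under a twist condition the same holds in any energy window, provided the averaged symbol is close to that of the canonical form. Integrability is a conclusion, drawn from the spectrum of a single operator.

## 1. Results

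### Setting

Let $n\ge2$ and $d=n-1$. On $\mathbb R^{2n}$ write $z_j=x_j+i\xi_j=\sqrt{2I_j}\,e^{-i\theta_j}$ and $H=I_1+\dots+I_n$. A hat denotes semiclassical Weyl quantization. A *symbol* is bounded with all derivatives and has an expansion in nonnegative integer powers of $\hbar$. A function is *invariant* if it is constant along the flow of $H$. An *invariant operator* is the quantization of an invariant symbol; it commutes with $\hat H$.

A *perturbation* is an operator $P=\hat H+\hbar^2\hat p$ with $p$ a real symbol. Its *averaged symbol* $q$ is the average of the leading term of $p$ along the flow of $H$. A *canonical form* is a perturbation
$$P_G=\hat H+\hbar^2G_\hbar(\hat I_1,\dots,\hat I_n),\qquad G_\hbar\sim G+\hbar G_1+\cdots .$$
Only bounded energies will matter, so all functions of $I$ are tacitly cut off outside a large ball.

Let $e_\ell$, $\ell\in\mathbb N^n$, be the Hermite basis, with joint eigenvalues $I_\ell=\hbar(\ell_j+\frac12)_j$. The space $\mathcal H_N$ spanned by the $e_\ell$ with $\sum\ell_j=N$ is the eigenspace of $\hat H$ of energy $\lambda=\hbar(N+n/2)$. A perturbation has a cluster of $\dim\mathcal H_N$ eigenvalues within $O(\hbar^2)$ of $\lambda$. For a compact interval $K\subset[0,\infty)$ we make two definitions.

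* $P$ and $P'$ are *isospectral over $K$* if their ordered clusters agree modulo $O(\hbar^\infty)$, uniformly for $\lambda\in K$.
* They are *conjugate over $K$* if $\|(U^*PU-P')1_K(\hat H)\|=O(\hbar^\infty)$ for a unitary Fourier integral operator $U$ whose canonical transformation preserves $H$.

Conjugate operators are isospectral. We prove converses.

For nonempty $B\subset\{1,\dots,n\}$, let $\mathbb R^B$ be the coordinate subspace and $V_B=\{v\in\mathbb R^B:\sum v_j=0\}$. Put
$$\mathcal C(K)=\{I\in[0,\infty)^n:\textstyle\sum I_j\in K\},$$
and let $K_\rho$ be the closed $\rho$-neighbourhood of $K$ in $[0,\infty)$.

A smooth real function $g$ *twists over $K$* if its Hessian $g''(I)$ is nondegenerate on $V_B$ for all $B$ and all $I\in\mathcal C(K)\cap\mathbb R^B$. This is Kolmogorov's condition on each face. It holds if the Hessian is definite. Twisting over $\{0\}$ is an open dense condition on the matrix $g''(0)$.

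### Statements

**Theorem 1.** *Let $g$ twist over $\{0\}$. For almost every $\alpha\in\mathbb R^n$, every canonical form $P_G$ with leading term $G=g+\alpha\cdot I$ has the following property. Any perturbation $P$ that is isospectral to $P_G$ over some $[0,\lambda_0]$, $\lambda_0>0$, is conjugate to $P_G$ over some $[0,\lambda_1]$, $\lambda_1>0$.*

Nothing is assumed about $P$ except its spectrum. Theorem 1 follows from a result for arbitrary energy windows.

**Theorem 2.** *There is an integer $\kappa=\kappa(n)$ with the following property. Let $g$ twist over a compact interval $\Lambda\subset[0,\infty)$. For almost every $\alpha$, setting $G=g+\alpha\cdot I$, there is $\varepsilon_0>0$ such that the following holds.*

*Let $0<\rho\le1$ and $K_\rho\subset\Lambda$. Let $P$ be a perturbation whose averaged symbol satisfies*
$$\|q-G(I)\|_{C^\kappa(H^{-1}(K_\rho))}\le\varepsilon_0\rho^\kappa .$$
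*If $P$ is isospectral over $K_\rho$ to a canonical form $P_G$ with leading term $G$, then $P$ is conjugate to $P_G$ over $K$. Moreover, $q\circ\Phi=G(I)$ on $H^{-1}(K)$ for a $C^\infty$ symplectomorphism $\Phi$ preserving $H$.*

The lower-order terms of $P$ and $P_G$ are unrestricted. The conditions on $\alpha$ are listed in Lemma 2.1. We add two complements.

**Proposition 3.**

*(a) Let $n\ge3$ and let $G$ be as in Theorem 1. There is a real invariant $b\in C_c^\infty$, flat at the origin, such that $P_G+\hbar^3\hat b$ is not isospectral over any $[0,\lambda_1]$, $\lambda_1>0$, to any canonical form with leading term $G$.*

*(b) Let $n=2$, and let $P,P'$ be isospectral over $K\subset(0,\infty)$. If the averaged symbol of $P$ is perfect Morse on each sphere $H^{-1}(\lambda)/S^1$, $\lambda\in K$, then so is that of $P'$.*

### Previous results and what is new

Guillemin, Uribe and Wang [GUW2, §§4–5] treat $n=2$ under the perfect Morse hypothesis. They construct a canonical form and show that the spectrum determines it. Their construction uses the fact that $(H,q)$ is automatically integrable when $n=2$. For one degree of freedom, Vũ Ngọc [V] recovers a generic Morse principal symbol up to symplectomorphism.

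With more degrees of freedom, the results I know are of the following kinds.

* Band invariants, with applications to special classes of potentials [GUW1].
* Results that assume integrability. These use the joint or equivariant spectrum of toric and semitoric systems [CPV, GUW3, LV], or compare surfaces of revolution with each other [Ze].
* Recovery of the *formal* Birkhoff series at an equilibrium [GPU, CdV], with applications to Taylor series and analytic potentials (for example [Wei]).
* Results on isospectral *deformations*, concerning KAM tori [PT] or Liouville metrics [HKLV].
* Results specific to planar billiards, notably the spectral determination of nearly circular ellipses [HZ].

Theorems 1 and 2 extend the spectral determination in [GUW2] to generic canonical forms in every dimension, and they derive the existence of the form from the spectrum. They give smooth conjugacy on a full region of phase space, including all resonant and singular tori, and to all orders in $\hbar$.

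By Proposition 3(a), this does not follow from formal Birkhoff theory, and the spectral hypothesis cannot be dropped even when $q=G(I)$. For $n=2$, Theorem 2 allows circles of critical points, which [GUW2] excludes. Proposition 3(b) shows that the hypothesis of [GUW2] is itself a spectral property.

I do not know whether closeness can be dropped in Theorem 2. In Theorem 1, the $\lambda_1$ obtained depends on $P$.

### Method

Write $q=G+f$. The *size* of one oscillation in the trace formula shows that Poincaré's obstructions to removing $f$ are quadratically small (§4). We solve the cohomological equation across all resonances, up to these obstructions, with a fixed loss of derivatives (§3). A Nash–Moser iteration then removes $f$ (§5).

The trace asymptotics are of Berry–Tabor type [BT]; their near-integrable form is familiar in physics [O]. Passing from a spectrum to families of periodic orbits is a key idea of [HZ]. The decomposition in Lemma 3.3 is modelled on [FP]. We use the standard semiclassical calculus, Egorov's theorem and the WKB construction [Zw, GS].

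By quantum averaging [We, GUW1], after a unitary pseudodifferential conjugation and modulo $O(\hbar^\infty)$, we have $P=\hat H+\hbar^2Q$. Here $Q$ is invariant and self-adjoint, with principal symbol $q$. We put $D=G_\hbar(\hat I)$. Isospectrality then says that $Q$ and $D$ have the same eigenvalues on $\mathcal H_N$ modulo $O(\hbar^\infty)$.

We write $\|\cdot\|_r$ for the $C^r(\mathbb R^{2n})$ norm and $\phi_q^s$ for the Hamiltonian flow of $q$. Our bracket is $\{a,b\}=\partial_Ia\cdot\partial_\theta b-\partial_\theta a\cdot\partial_Ib$. Constants $c,C,C_r$, and the meaning of "large $T$", depend only on $G$ and $\Lambda$, and on $r$ where indicated.

## 2. The generic conditions

Fix
$$\tau=2d+5,\qquad M=2\tau+8,\qquad \sigma=d+5.$$
Choose $\eta>0$ so small that, for each $B$, the form $g''|_{V_B}$ is nondegenerate on the closed $2\eta$-neighbourhood of $\mathcal C(\Lambda_\eta)\cap\mathbb R^B$.

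Identify $\Gamma=\{k\in\mathbb Z^n:\sum k_j=0\}$ with $\mathbb Z^d$ by dropping the last coordinate. Put
$$\omega=(\partial_jG-\partial_nG)_{j\le d},\qquad h_k=k\cdot\nabla G=k\cdot\omega\quad(k\in\Gamma).$$
By the twist condition, $(\lambda,\omega)$, with $\lambda=\sum I_j$, are local coordinates near $\mathcal C(\Lambda_\eta)$, with uniform bounds.

Let $T$ be a positive integer. A *$T$-pair of energy* $\lambda\in\Lambda_\eta$ is a pair $(B,J)$ such that $J\in\mathbb R^B$ lies within $\eta$ of $\mathcal C(\Lambda_\eta)\cap\mathbb R^B$, $\sum J_j=\lambda$, and
$$m-T\nabla G(J)\perp V_B\quad\text{for some }m\in\mathbb Z^n .$$
Its *action*
$$A=2\pi\big(m\cdot J-TG(J)\big)$$
is well defined modulo $2\pi\lambda$.

A *$T$-torus* is a $T$-pair with $B=\{1,\dots,n\}$ and all $J_j\ge1/T$. For such a pair, $T\omega(J)\in\mathbb Z^d$.

Call $\lambda$ *$T$-good* if the action of each $T$-torus of energy $\lambda$ differs from that of every other $T$-pair of energy $\lambda$ by at least $T^{-\tau}$ in $\mathbb R/2\pi\lambda\mathbb Z$. A *good $T$-torus* is one whose energy is $T$-good.

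**Lemma 2.1.** *For almost every $\alpha$ the following hold.*

* **(G1)** *For each $k\in\Gamma\setminus0$, zero is a regular value of $h_k(I(z))$ near $H^{-1}(\Lambda)$.*
* **(G2)** *For each $k\in\Gamma\setminus0$ and each positive rational $\lambda\in\Lambda$, the mean of $h_k$ over the simplex $\mathcal C(\{\lambda\})$ is not an integer.*
* **(G3)** *For all large $T$, the energies in $\Lambda_\eta$ that are not $T$-good have measure less than $1/T$.*

*Proof.* Since $h_k=k\cdot\nabla g+k\cdot\alpha$, condition (G1) follows from Sard's theorem, and (G2) excludes countably many hyperplanes.

For (G3), restrict $\alpha$ to a unit cube and fix $\lambda$. We may assume $\lambda\ge n/T$, since otherwise there is no $T$-torus. By the twist condition, $T$-pairs of energy $\lambda$ with the same $B$ are $c/T$-separated. A $T$-torus is also at distance at least $1/T$ from every proper coordinate subspace.

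Divide the unit cube into cubes of side about $c'/T$, with $c'$ small. Any $T$-pair occurring for some $\alpha$ in a small cube continues, with $m$ and $\lambda$ fixed, to a smooth and uniformly Lipschitz branch $J(\alpha)$ on that cube. Separation at the centre shows that there are $O(T^d)$ branches. Since $J$ is a critical point of $m\cdot I-TG$ in the directions $V_B$, we have $\nabla_\alpha A=-2\pi TJ$.

Suppose that at some point of the small cube one branch is a $T$-torus and another is a different $T$-pair. There $|\nabla_\alpha(A-A')|\ge c$. If $c'$ is small, one partial derivative of $A-A'$ is therefore bounded away from zero on the whole small cube.

Along a segment in that direction, $A-A'$ is monotone and varies by $O(1)$. It therefore comes near at most $CT$ multiples of $2\pi\lambda$. The proportion of the small cube on which it is within $T^{-\tau}$ of such a multiple is at most $CT^{2-\tau}$.

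Summing over pairs of branches, the set of $\alpha$ for which $\lambda$ is not $T$-good has measure at most $CT^{2d+2-\tau}=CT^{-3}$. By Fubini's theorem and Markov's inequality, the bound in (G3) fails at $T$ on a set of $\alpha$ of measure $O(T^{-2})$. The Borel–Cantelli lemma finishes the proof. ∎

Fix such an $\alpha$ from now on.

## 3. The cohomological equation

An invariant function $f\in C_c^\infty$ is the sum of its components $f_k$, $k\in\Gamma$, of weight $e^{ik\cdot\theta}$ under the torus action. They satisfy
$$\{G,f_k\}=ih_kf_k,\qquad \|f_k\|_r\le C_r\langle k\rangle^{-d-1}\|f\|_{r+d+1}.\tag{1}$$
The modulus $|f_k|$ is a function of $I$. By Taylor's formula in $z_j$, all derivatives of $f_k$ of order less than $|k_j|$ vanish on $\{z_j=0\}$.

Define the obstruction
$$\operatorname{Obs}_T(f)=\sup\{|f_k|(J): J\text{ a good $T$-torus},\ k\in\Gamma,\ h_k(J)=0\}.$$
The mode $k=0$ is included. In the rest of this section $f$ is supported in $H^{-1}(\Lambda)$, and $Z_k=\{h_k=0\}\subset\mathbb R^{2n}$.

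**Lemma 3.1.** *For each $I\in\mathcal C(\Lambda)$ and $k\in\Gamma\setminus0$ there is an index $j$ with*
$$|\partial_jh_k(I)|\ge c|k|,\qquad I_j+|k_j|/|k|\ge c .$$

*Proof.* For unit vectors $v$ with $\sum v_j=0$, consider
$$\sum_j|(G''(I)v)_j|\,(I_j+|v_j|).$$
Suppose this vanishes, and put $B=\{j:I_j+|v_j|>0\}$. Then $I\in\mathbb R^B$, and $v$ lies in the kernel of $G''(I)|_{V_B}$. This contradicts the twist condition. By compactness the sum has a positive lower bound. Take $v=k/|k|$. ∎

**Lemma 3.2.** *For large $T$, every point of $\mathcal C(\Lambda)$ is within $C/T$ of a good $T$-torus. Moreover, for every $k\in\Gamma$,*
$$\sup_{Z_k}|f_k|\le\operatorname{Obs}_T(f)+C(\langle k\rangle/T)^{1/2}\|f_k\|_1 .$$

*Proof.* As a function of $I$, $|f_k|$ is $\frac12$-Hölder with constant $C\|f_k\|_1$. Let $J\in\mathcal C(\Lambda)$ with $h_k(J)=0$, and put $\varrho=C_1\langle k\rangle/T$. We may assume that $\varrho$ is below a small constant, since otherwise the inequality is trivial.

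If $k=0$, increase every coordinate of $J$ by $\varrho$.

If $k\neq0$, take $j$ from Lemma 3.1. When $J_j\le\varrho$ we have $k_j\ne0$, so $f_k$ vanishes on $\{I_j=0\}$ and the Hölder bound suffices. When $J_j>\varrho$, increase the other coordinates by a small multiple of $\varrho$, and restore $h_k=0$ by changing $J_j$ by at most $\varrho/2$.

We now have a point within $C\varrho$ of $J$ at which $h_k=0$ and all coordinates are at least $c\varrho$. Use the coordinates $(\lambda,\omega)$. By (G3), increasing $\lambda$ by at most $1/T$ makes it $T$-good. The space $\{k\cdot\omega=0\}$ is spanned by integer vectors of length at most $C\langle k\rangle$. So moving $\omega$ within this space by at most $C\langle k\rangle/T$ makes $T\omega$ integral.

If $C_1$ is large, the result is a good $T$-torus within $C\varrho$ of $J$ on which $h_k=0$. Both assertions follow. ∎

The next lemma handles the small divisors. The gradient of $h_k$ can be small only near a subspace $\{z_j=0\}$, and for large $k$ the function $f_k$ vanishes to high order there.

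**Lemma 3.3.** *Let $k\ne0$ and $h=h_k/|k|$. There are smooth functions $u,e$ of weight $k$, supported in a fixed compact set, such that*
$$f_k=hu+e,\qquad\|u\|_r\le C_r\|f_k\|_{r+2}\ \ (r\ge0),\qquad\|e\|_0\le\sup_{Z_k}|f_k| .$$
*The constants are independent of $k$.*

*Proof.* The functions $h$ form a bounded set in $C^\infty$. Hence
$$\delta=(|h|+|dh|^2)^{1/2}$$
is bounded and Lipschitz, uniformly in $k$. By (G1) it is positive on $H^{-1}(\Lambda)$.

For small fixed $c$, the Whitney construction [Hö, §1.4] gives finitely many balls $\mathcal B_\mu$ with centres $x_\mu\in H^{-1}(\Lambda)$ and radii $c\delta_\mu$, where $\delta_\mu=\delta(x_\mu)$. Their overlap is uniformly bounded. It also gives nonnegative $\chi_\mu\in C_c^\infty(\mathcal B_\mu)$ with $|\nabla^p\chi_\mu|\le C_p\delta_\mu^{-p}$ and $\sum\chi_\mu\le1$, the sum being equal to $1$ on $H^{-1}(\Lambda)$. Let $\mathcal B_\mu^*$ be the concentric ball of radius $\delta_\mu$.

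We claim that
$$\sup_{\mathcal B_\mu^*}|\nabla^pf_k|\le C_r\delta_\mu^{r+2-p}\|f_k\|_{r+2}\qquad(p\le r+2).\tag{2}$$
Take $j$ from Lemma 3.1 at $I(x_\mu)$. Then $\delta_\mu\ge c|z_j(x_\mu)|$. If $|k_j|\ge r+2$, Taylor expansion from $\{z_j=0\}$ gives (2). Otherwise, either $I_j(x_\mu)\ge c/2$, or $k$ lies in a finite set depending on $r$. In both cases $\delta_\mu\ge c_r>0$, in the second by (G1), and (2) is trivial.

The rescaled functions $\tilde h(y)=\delta_\mu^{-2}h(x_\mu+\delta_\mu y)$ are uniformly bounded in $C^\infty(|y|\le1)$, and $|\tilde h(0)|+|d\tilde h(0)|^2=1$. Fix a small $c_0>0$, and take the constant $c$ in the radii much smaller. There are two cases.

* If $|\tilde h(0)|>c_0$, then $|\tilde h|\ge c_0/2$ on $|y|\le c$. Put $e_\mu=0$.
* If $|\tilde h(0)|\le c_0$, rotate the coordinates so that $d\tilde h(0)$ points along $y_1$. The implicit function theorem gives $\tilde h=(y_1-\gamma(y'))a(y)$ on a box inside the unit ball that contains $\{|y|\le c\}$ and the graph of $\gamma$. The functions $\gamma,a,1/a$ have uniform $C^\infty$ bounds. Let $e_\mu(y)$ be the value of $f_k$ at the point $(\gamma(y'),y')$, which lies in $Z_k$.

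In both cases $u_\mu=(f_k-e_\mu)/h$ is smooth on $\mathcal B_\mu$, and $|e_\mu|\le\sup_{Z_k}|f_k|$. Division in the rescaled variables loses at most one derivative. So (2) gives
$$|\nabla^r(\chi_\mu u_\mu)|\le C_r\delta_\mu^{-r-2}\sum_{p\le r+1}\delta_\mu^p\sup_{\mathcal B^*_\mu}|\nabla^pf_k|\le C_r\|f_k\|_{r+2}.$$

Let $u$ and $e$ be the weight $k$ components of $\sum\chi_\mu u_\mu$ and $\sum\chi_\mu e_\mu$. Taking these components preserves the estimates. It also preserves the identity $f_k=hu+e$, because $h$ is torus invariant. ∎

**Proposition 3.4.** *Every real invariant $f\in C_c^\infty$ supported in $H^{-1}(\Lambda)$ can be written as $f=\{G,u\}+e$, with $u,e$ real, invariant and supported in a fixed compact set, so that for all $r$ and all large $T$*
$$\|u\|_r\le C_r\|f\|_{r+\sigma-2},\qquad \|e\|_0\le CT^d\operatorname{Obs}_T(f)+CT^{-1/2}\|f\|_\sigma .$$
*In particular, if $\operatorname{Obs}_T(f)=0$ for all large $T$, then $f=\{G,u\}$.*

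*Proof.* Divide each function $u$ of Lemma 3.3 by $i|k|$, sum over $k\ne0$, and take the real part. By (1) the series converges in $C^\infty$ and satisfies the first estimate. The remainder satisfies
$$\|e\|_0\le\sum_{k\in\Gamma}\sup_{Z_k}|f_k|.$$
Use Lemma 3.2 for $|k|\le T$, and the trivial bound $(\langle k\rangle/T)^{1/2}\|f_k\|_1$ for $|k|>T$. Then sum using (1). Since $e$ does not depend on $T$, letting $T\to\infty$ gives the last assertion. ∎

## 4. The spectrum controls the obstruction

Fix a large $T$ and a good $T$-torus $J$ of energy $\lambda\in\Lambda$. Put $t=2\pi T$, and let $A$ be the action of $J$ computed with $m=(T\omega(J),0)$. Let $Q$ be a self-adjoint invariant operator whose principal symbol $q$ equals $G+f$ near $H^{-1}(\lambda)$, where $f$ is invariant and
$$\varepsilon:=\|f\|_2\le T^{-M}.$$

Let $\hbar=\lambda/(N+n/2)\to0$, and write $\operatorname{Tr}_N$ for the trace on $\mathcal H_N$. This limit is always taken with $Q,T,J$ fixed. Remainders in $\hbar$ may therefore depend on these data, while the constants $C$ do not.

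Fix $\psi\in C_c^\infty((1,2))$ with $\psi\ge0$ and $\int\psi=1$. For a sequence $(a_N)$ set
$$\mathcal M_L(a_N)=\frac1L\sum_N\psi(N/L)\,\hbar^{d/2}e^{-iA/\hbar}a_N .$$
As $L\to\infty$, this mean extracts the oscillation with action $A$. We use two standard facts.

**(F1) Oscillatory form of the trace** [Me, GS]. Let $X$ be an invariant operator. Modulo $O(\hbar^\infty)$, $\operatorname{Tr}_N(Xe^{-itQ/\hbar})$ is a finite sum of integrals
$$\hbar^{-p}\int e^{i\varphi(y)/\hbar}a(y;\hbar)\,dy$$
with real phases and compactly supported classical amplitudes. Critical points in the essential support of $a$ correspond to points $x\in H^{-1}(\lambda)$ in the microsupport of $X$ such that $\phi_H^s\phi_q^t(x)=x$ for some $s$. The critical value is the action $\oint\xi\,dx-tq(x)$ of the resulting loop.

This is the usual trace of a Fourier integral operator, applied after writing the projector onto $\mathcal H_N$ as $\frac1{2\pi}\int_0^{2\pi}e^{-is(\hat H-\lambda)/\hbar}ds$.

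**(F2) Quantum action-angle variables.** On the part of $H^{-1}(\lambda)/S^1$ where all $I_j>0$, use the coordinates $(\theta_j-\theta_n,I_j)_{j\le d}$, again written $(\theta,I)$. Send $e_\ell$ to $e^{iI_\ell\cdot\theta/\hbar}$. Microlocally on this region, an invariant operator becomes a classical pseudodifferential operator on antiperiodic functions of $\theta\in\mathbb T^d$, with the same principal symbol.

One can see this directly. If $X$ has anti-Wick symbol $a$, then
$$\langle Xe_\ell,e_{\ell+k}\rangle=\int_{[0,\infty)^n} a_k\big|_{\theta=0,\,I=\hbar y}\ \prod_j\frac{y_j^{\ell_j+k_j/2}e^{-y_j}}{\sqrt{\ell_j!\,(\ell_j+k_j)!}}\,dy .$$
Laplace's method and the rapid decay of $a_k$ give the symbol expansion. Below, $d\theta$ has total mass one.

Choose $\chi(I)$ equal to $1$ for $|I-J|\le T^{-2}$ and supported in $|I-J|<2T^{-2}$.

**Lemma 4.1.** $\mathcal M_L\big(\operatorname{Tr}_N((1-\chi(\hat I))e^{-itQ/\hbar})\big)=O(L^{-\infty})$.

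*Proof.* Suppose $x\in H^{-1}(\lambda)$ and $\phi_H^{s_0}\phi_q^t(x)=x$, with $0\le s_0<2\pi$. We first approximate this loop by a $T$-pair.

The map $\phi_G^{-s}\phi_q^s$ is the flow of the time-dependent Hamiltonian $f\circ\phi_G^s$, and $\|d\phi_G^s\|\le CT$ for $0\le s\le t$. Hence
$$|\phi_q^s(x)-\phi_G^s(x)|\le CT^3\varepsilon .$$
Also, $I$ varies by at most $CT\varepsilon$ along the loop.

Let $B=\{j:I_j(x)>\varepsilon\}$, which is nonempty because $\lambda\ge n/T$. For $j\in B$, the coordinate $z_j$ does not vanish on the loop, and $|\dot\theta_j|\le C$. The winding number $m'_j$ of $\theta_j$ satisfies
$$2\pi m_j'=t\,\partial_jG(I(x))+s_0+O(T^3\sqrt\varepsilon).$$
Put $m'_j=0$ for $j\notin B$. By the twist condition and the inverse function theorem, there is a $T$-pair $(B,J')$ of energy $\lambda$, with integer vector $m'$, such that
$$|J'-I(x)|\le CT^2\sqrt\varepsilon .$$

For $j\in B$ we have $\oint\xi_jdx_j=\oint I_jd\theta_j=2\pi m_j'I_j(x)+O(T^2\varepsilon)$. For $j\notin B$ we have $|z_j|\le C\sqrt\varepsilon$ on the loop, so the integral is $O(T\sqrt\varepsilon)$. The action of the loop therefore differs from that of $(B,J')$ by at most
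$$CT^3\sqrt\varepsilon\le CT^{-\tau-1}.$$

If the action of the loop is $A$ modulo $2\pi\lambda$, goodness forces $J'=J$, and then $|I(x)-J|<\frac12T^{-2}$. So in (F1), with $X=1-\chi(\hat I)$, no critical value is congruent to $A$.

Split each amplitude into a part supported where $d\varphi\ne0$ and a part supported where $\varphi-A\notin2\pi\lambda\mathbb Z$. The first part contributes $O(\hbar^\infty)$. Since $1/\hbar=(N+n/2)/\lambda$, repeated summation by parts in $N$ shows that the second part contributes $O(L^{-\infty})$. ∎

**Proposition 4.2.** *Suppose $Q$ and $D$ have the same eigenvalues on $\mathcal H_N$ modulo $O(\hbar^\infty)$. Then*
$$|f_k|(J)\le CT^3\varepsilon^2\qquad\text{whenever }h_k(J)=0 .$$

*Proof.* Use (F2). The operator $e^{isG(\hat I)/\hbar}e^{-isQ/\hbar}$ is the propagator of a time-dependent self-adjoint operator with principal symbol
$$F_s(\theta,I)=f(\theta+s\omega(I),I).$$
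Where all $n$ actions are at least $1/(2T)$, a derivative of $F_s$ of order at most two that contains $p$ differentiations in $I$ is bounded by $CT^p\varepsilon$.

Consider initial points near $\operatorname{supp}\chi$. Up to time $t$, the flow of $F_s$ moves $I$ by $O(T\varepsilon)$ and $\theta$ by $O(T^2\varepsilon)$, and its differential is $1+O(T^3\varepsilon)$. So there are no caustics. The flow has the form
$$(\theta+\partial_Iw_s,I)\mapsto(\theta,I+\partial_\theta w_s),$$
where $w_s(\theta,I)$ is periodic in $\theta$ and solves
$$\partial_sw_s+F_s(\theta,I+\partial_\theta w_s)=0,\qquad w_0=0 .$$
For $w=w_t$ this gives
$$|\partial_Iw|\le CT^2\varepsilon,\qquad|w''|\le CT^3\varepsilon,\qquad w=-\int_0^tF_s\,ds+O(T^3\varepsilon^2).\tag{3}$$

By the WKB construction, the propagator at time $t$ multiplies $e^{iI\cdot\theta/\hbar}$ by $e^{iw/\hbar}a(\theta,I;\hbar)$, modulo $O(\hbar^\infty)$. The amplitude $a$ is classical, and its leading term has modulus
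$$|\det(1+\partial_\theta\partial_Iw)|^{1/2}=1+O(T^3\varepsilon).$$
The subprincipal symbol of $Q$ is real, so it affects only the argument of this leading term. Thus, modulo $O(\hbar^\infty)$,
$$\operatorname{Tr}_N(\chi(\hat I)e^{-itQ/\hbar})=\sum_\ell\chi(I_\ell)\int e^{i(w(\theta,I_\ell)-tG(I_\ell))/\hbar}a(\theta,I_\ell;\hbar)\,d\theta .$$

Apply Poisson summation in $(\ell_1,\dots,\ell_d)$. The resulting phases are $2\pi m'\cdot I-tG+w$, with $m'\in\mathbb Z^d$. On $\operatorname{supp}\chi$, only $m'=T\omega(J)$ gives a critical point in $I$, and the other terms sum to $O(\hbar^\infty)$.

For each $\theta$ this critical point is unique and lies within $CT\varepsilon$ of $J$. The Hessian there is $-t\,\partial_I\omega(J)+O(T^3\varepsilon)$. By (3) the critical value is $A+S(\theta)$, where
$$S(\theta)=-\int_0^tf(\theta+s\omega(J),J)\,ds+O(T^3\varepsilon^2).\tag{4}$$
Stationary phase in $I$ alone gives
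$$\hbar^{d/2}e^{-iA/\hbar}\operatorname{Tr}_N(\chi(\hat I)e^{-itQ/\hbar})=c_J\int e^{iS(\theta)/\hbar}\tilde a(\theta)\,d\theta+O(\hbar).$$
Here $|\tilde a|\le1+CT^3\varepsilon$, and $c_J\ne0$ depends only on $G,T,J$.

We have $|S|\le CT\varepsilon<2\pi\lambda$. So the mean over $N$ of $e^{iS/\hbar}$ tends to $1$ where $S=0$ and to $0$ elsewhere. By dominated convergence and Lemma 4.1,
$$\lim_{L\to\infty}\mathcal M_L(\operatorname{Tr}_Ne^{-itQ/\hbar})=c_J\int_{\{S=0\}}\tilde a\,d\theta .$$
For $D$ the same limit is $c_Je^{-itG_1(J)}$, which has modulus $|c_J|$.

The two limits agree. Hence $\{S\ne0\}$ has measure at most $CT^3\varepsilon$, and so
$$\|S\|_{L^1}\le CT^4\varepsilon^2 .$$
If $h_k(J)=0$, the $k$-th Fourier coefficient of the integral in (4) has modulus $t|f_k|(J)$. The proposition follows. ∎

Now let $f=0$. Then $e^{itD/\hbar}e^{-itQ/\hbar}$ is pseudodifferential near $H^{-1}(\lambda)$. By (F2), its diagonal entries near $J$ are the values $v(I_\ell;\hbar)$ of a classical symbol.

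**Lemma 4.3.** *When $f=0$,*
$$\lim_{L\to\infty}\mathcal M_L(\operatorname{Tr}_Ne^{-itQ/\hbar})=c_Je^{-itG_1(J)}v(J;0).$$
*If $Q$ and $D$ are also isospectral as in Proposition 4.2, and $v=1+\hbar^pv_p+O(\hbar^{p+1})$ near $J$ for some $p\ge0$, then $v_p(J)=0$.*

*Proof.* The localized trace is $\sum_\ell\chi(I_\ell)e^{-itG_\hbar(I_\ell)/\hbar}v(I_\ell;\hbar)$. Poisson summation, stationary phase and Lemma 4.1 give the first assertion. Applied to $v-1$, they give
$$L^p\mathcal M_L\big(\operatorname{Tr}_N(e^{-itQ/\hbar}-e^{-itD/\hbar})\big)\longrightarrow c_Je^{-itG_1(J)}v_p(J)\int\psi(y)(\lambda/y)^p\,dy .$$
Under isospectrality the left side tends to zero. ∎

## 5. Proof of Theorem 2: the principal symbol

**Parameters.** Put
$$\beta=4M\sigma,\qquad r_0=12\sigma(M+1+\sigma+\beta),\qquad\kappa=(12M+1)r_0,$$
$$T_0=\lceil C_0\rho^{-12r_0}\rceil,\qquad T_{j+1}=\lceil T_j^{1+1/(4M)}\rceil,$$
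where $C_0$ is a large constant.

For $j\ge-1$ let $K^j=K_{\rho(1+2^{-j-1})/2}$. These intervals decrease from $K_\rho$ to $K_{\rho/2}$. Choose $\chi_j:[0,\infty)\to[0,1]$ equal to $1$ on $K^{j+1}$ and supported in the interior of $K^j$ relative to $[0,\infty)$, with $\|\chi_j(H)\|_r\le C_r(2^j/\rho)^r$.

If $C_0$ is large, then
$$\|\chi_j(H)f\|_r\le T_j^{1/12}\|f\|_r\tag{5}$$
for all $r\le r_0$ and $j\ge0$. For any other fixed $r$, (5) holds for all large $j$.

**Induction hypothesis.** We construct invariant operators $Q_j$, conjugate to $Q$ by unitaries commuting with $\hat H$. The principal symbol of $Q_j$ equals $G+f^{(j)}$ on $H^{-1}(K^j)$. The functions $f^{(j)}$ are invariant, supported in a fixed compact set, and satisfy
$$\|f^{(j)}\|_\sigma\le T_j^{-M},\qquad1+\|f^{(j)}\|_{r_0}\le T_j^\beta.\tag{6}$$
Start with $Q_0=Q$ and $f^{(0)}=\chi_{-1}(H)(q-G)$. Then $\|f^{(0)}\|_{r_0}\le C\varepsilon_0\rho^{12Mr_0}$, so (6) holds if $\varepsilon_0$ is small.

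**Inductive step.** Write $T=T_j$ and $\tilde f=\chi_j(H)f^{(j)}$. The operator $Q_j$ is still isospectral to $D$, so Proposition 4.2 applies at every good $T$-torus whose energy lies in $\operatorname{supp}\chi_j$. Hence
$$\operatorname{Obs}_T(\tilde f)\le CT^{3-2M},\qquad\|\tilde f\|_\sigma\le T^{1/12-M}.$$
Proposition 3.4 gives $\tilde f=\{G,u\}+e$, with
$$\|u\|_2\le CT^{1/12-M},\qquad\|e\|_0\le CT^{-M-5/12}.$$

Let $v_j$ be the convolution of $u$ with a radial, compactly supported mollifier at scale $1/T$. It is invariant and satisfies $\|v_j\|_r\le\|u\|_r$, as well as
$$\|u-v_j\|_1\le CT^{-1}\|u\|_2,\qquad\|v_j\|_{r+1}\le C_rT^{\sigma-1}\|\tilde f\|_r\quad(r\ge\sigma).$$
Let $\Phi_j$ be the time-one map of $v_j$, and put
$$Q_{j+1}=e^{i\hat v_j/\hbar}Q_je^{-i\hat v_j/\hbar},\qquad f^{(j+1)}=(G+\tilde f)\circ\Phi_j-G .$$
Since $\Phi_j$ preserves $H$, Egorov's theorem shows that $Q_{j+1}$ has the required principal symbol.

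By Taylor's formula,
$$f^{(j+1)}=e+\{G,u-v_j\}+O\big(\|v_j\|_2^2+\|v_j\|_1\|\tilde f\|_1\big).$$
Therefore
$$\|f^{(j+1)}\|_0\le CT^{-M-5/12}.\tag{7}$$

Since $\|v_j\|_2\le1$, the standard tame estimates for flows and compositions [Ha] give
$$\|f^{(j+1)}\|_r\le C_r(1+\|\tilde f\|_r+\|v_j\|_{r+1}).$$
Together with (5), this yields
$$1+\|f^{(j+1)}\|_r\le T_j^\sigma\,(1+\|f^{(j)}\|_r).\tag{8}$$
For $r=r_0$, (8) holds for all $j$ if $C_0$ is large. For any other fixed $r\ge\sigma$, it holds for all large $j$.

Since $T_{j+1}^\beta\ge T_j^{\beta+\sigma}$, the second bound in (6) propagates. Interpolating between (7) and (8) gives
$$\|f^{(j+1)}\|_\sigma\le CT^{-M-\frac5{12}+\frac\sigma{r_0}(M+1+\sigma+\beta)}=CT^{-M-1/3}.$$
As $T_{j+1}^M\le2^MT^{M+1/4}$, this is at most $T_{j+1}^{-M}$ if $C_0$ is large. The induction is complete.

**Convergence.** By (8), for every $r$ the sequence $T_j^{-\beta}\|f^{(j)}\|_r$ is bounded. The exponent $\beta$ does not depend on $r$. Interpolation with (6) therefore gives $\|f^{(j)}\|_r=O(T_j^{-2})$ for every $r$, and hence $\|v_j\|_r=O(T_j^{-1})$.

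Run the flows of $-v_0,-v_1,\dots$ successively, smoothly reparametrized on time intervals of lengths $\frac12,\frac14,\dots$. Because $T_j$ grows faster than any exponential, this defines a smooth, compactly supported, invariant Hamiltonian on $[0,1]\times\mathbb R^{2n}$. The inverse of its time-one map is
$$\Phi=\lim_{j\to\infty}\Phi_0\circ\dots\circ\Phi_j ,$$
and $q\circ\Phi=G$ on $H^{-1}(K_{\rho/2})$.

The quantum propagator of this Hamiltonian is a unitary Fourier integral operator commuting with $\hat H$. After conjugating by it, we may assume that $q=G$ on $H^{-1}(K_{\rho/2})$.

## 6. Proof of Theorem 2: the lower-order terms

Let $K'$ be a relatively open interval of $[0,\infty)$ with $K_{\rho/4}\subset K'\subset K_{\rho/2}$. Suppose that for some $j\ge1$,
$$Q=D+\hbar^jR\quad\text{microlocally on }H^{-1}(K'),$$
where $R$ is invariant and self-adjoint, with principal symbol $b$. We claim that
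$$|b_k|(J)=0\tag{9}$$
whenever $T$ is large, $J$ is a good $T$-torus with energy in $K'$, and $h_k(J)=0$. We apply Lemma 4.3, keeping its notation.

**The case $j=1$.** The leading term of $v$ is
$$v(I;0)=\int\exp\Big(-i\int_0^tb(\theta+s\omega(I),I)\,ds\Big)d\theta .\tag{10}$$
By Lemma 4.3 it equals $1$ at $J$. The integrand is continuous and has modulus one, so the inner integral is a constant in $2\pi\mathbb Z$. This proves (9) for $k\ne0$, and it gives $Tb_0(J)\in\mathbb Z$. It remains to show that the torus average $b_0$ vanishes.

Work in the interior of $\mathcal C(K')$, in the local coordinates $(\lambda,\omega)$. At good energies, the difference quotients of $b_0$ along the lattice $T^{-1}\mathbb Z^d$ are integers. Letting $T\to\infty$ shows that $\partial_\omega b_0$ is integer valued, hence equal to a constant $\nu\in\mathbb Z^d$. So
$$b_0=\nu\cdot\omega+\gamma(\lambda)$$
with $\gamma$ smooth. On compact subintervals, $T\gamma(\lambda)\in\mathbb Z$ at every $T$-good energy, for all large $T$.

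By (G3), $\gamma$ is rational almost everywhere. Its derivative vanishes almost everywhere on each level set, so $\gamma$ is constant. Since $T\gamma\in\mathbb Z$ for all large $T$, we get $\gamma\in\mathbb Z$.

Finally, $\operatorname{Tr}_N(Q-D)=O(\hbar^\infty)$. The leading term of this trace shows that $b_0$ has mean zero on each simplex $\mathcal C(\{\lambda\})$. By (G2), $\nu=0$, and then $\gamma=0$.

**The case $j\ge2$.** Write $R=R^0+R'$, where $R^0$ is the torus average of $R$. Then $R^0$ is diagonal in the Hermite basis, and $R'$ has zero diagonal. Suppose that $\hbar^jR^0$ is $O(\hbar^p)$ over $K'$, with symbol $\hbar^pE(I)+\cdots$, where $j\le p\le2j-1$. This holds initially with $p=j$ and $E=b_0$.

Factor
$$e^{itD/\hbar}e^{-itQ/\hbar}=e^{-it\hbar^{j-1}R^0}W .$$
Let $R'(s)$ be the Heisenberg evolution of $R'$ under the diagonal operator $D+\hbar^jR^0$. The Dyson expansion is
$$W=1-i\hbar^{j-1}\int_0^tR'(s)\,ds-\hbar^{2j-2}\iint_{0<s'<s<t}R'(s)R'(s')\,ds'\,ds+O(\hbar^{3j-3}).$$
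The linear term has exactly zero diagonal. Put
$$Y(\theta,I)=\int_0^t(b-b_0)(\theta+s\omega(I),I)\,ds.$$
Then
$$v=1-it\hbar^{p-1}E-\tfrac12\hbar^{2j-2}\int Y^2d\theta+O(\hbar^p).$$

If $p<2j-1$, Lemma 4.3 gives $E=0$ on all good tori. These are dense by Lemma 3.2, so $E=0$ over $K'$ and we may increase $p$. In particular $b_0=0$.

When $p=2j-1$, Lemma 4.3 gives
$$itE(J)+\tfrac12\int Y(\theta,J)^2d\theta=0.$$
Both $E$ and $Y$ are real, so $Y(\cdot,J)=0$. This proves (9).

**Conclusion.** Choose $\chi_*\in C_c^\infty(K')$ equal to $1$ near $K_{\rho/4}$. By (9) and Proposition 3.4, $\chi_*(H)b=\{G,u_j\}$ for a real invariant $u_j\in C_c^\infty$. Then
$$e^{i\hbar^{j-1}\hat u_j}\,Q\,e^{-i\hbar^{j-1}\hat u_j}=D+O(\hbar^{j+1})$$
microlocally over a smaller neighbourhood of $K_{\rho/4}$. So the induction on $j$ continues.

By the Campbell–Hausdorff formula and Borel's lemma, the product of the unitaries with $j\ge2$ is realized to all orders by $e^{-i\hbar\hat u}$, for a real invariant symbol $u$. After these conjugations, the full symbol of $Q-D$ vanishes on $H^{-1}(K_{\rho/4})$. Hence $\|(Q-D)1_K(\hat H)\|=O(\hbar^\infty)$, and Theorem 2 is proved. ∎

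## 7. Proofs of Theorem 1 and Proposition 3

**Proof of Theorem 1.** By continuity, $g$ twists over some $\Lambda=[0,\lambda_*]$ with $\lambda_*>0$. Take $\alpha$ as in Lemma 2.1. The origin is a critical point of every $h_k(I(z))$, so (G1) gives
$$k\cdot\nabla G(0)\ne0\qquad(k\in\Gamma\setminus0).\tag{11}$$

We first make $q-G$ flat at the origin, by the usual formal argument [Sj, GPU]. The Taylor series of an invariant symbol consists of monomials $\hbar^pz^a\bar z^{a'}$ with $|a|=|a'|$. For fixed $N$, the quantization of such a monomial is $O(\hbar^{p+|a|})$ on $\mathcal H_N$, and Taylor remainders obey the corresponding bounds.

The quadratic part of $q$ is a Hermitian form. Conjugation by a metaplectic operator covering an element of $U(n)$ turns it into $\sum\mu_jI_j$. Comparing the clusters $N=0$ and $N=1$ to first order in $\hbar$ shows that the $\mu_j$ are the numbers $\partial_jG(0)$. After a permutation, $\mu=\nabla G(0)$.

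By (11), Birkhoff's procedure removes all monomials with $a\ne a'$, using invariant generators. Borel summation realizes this by a unitary Fourier integral operator commuting with $\hat H$. The Taylor series of $Q$ is now that of a formal series $F(\hat I,\hbar)$. For fixed $N$, its eigenvalues on $\mathcal H_N$ have the expansions $F(I_\ell,\hbar)$.

By (11), these expansions are distinguished by their first-order terms. Isospectrality therefore gives $F(I_\ell,\hbar)\sim G_\hbar(I_\ell)$ for every $\ell\in\mathbb N^n$. Each coefficient of a power of $\hbar$ is a polynomial in $\ell$, so $F$ is the Taylor series of $G_\hbar$. In particular, $q-G$ is flat at the origin.

Take $K=[0,\rho]$, so that $K_\rho=[0,2\rho]$. By flatness,
$$\|q-G\|_{C^\kappa(H\le2\rho)}=O(\rho^\infty).$$
For small $\rho$ this is at most $\varepsilon_0\rho^\kappa$, and $2\rho\le\min(\lambda_0,\lambda_*)$. Theorem 2 applies, and we take $\lambda_1=\rho$. ∎

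**Proof of Proposition 3(a).** By Lemma 3.2, choose good $T_\mu$-tori $J^\mu$ with distinct energies tending to zero. The vector $\omega(J^\mu)$ is rational and $d\ge2$, so there is $k^\mu\in\Gamma\setminus0$ with $h_{k^\mu}(J^\mu)=0$. Put
$$b=\sum_\mu c_\mu\psi_\mu(I)\cos(k^\mu\cdot\theta).$$
Here the $\psi_\mu$ are bump functions with small disjoint supports in $(0,\infty)^n$ and $\psi_\mu(J^\mu)=1$. The $c_\mu>0$ decrease fast enough that $b$ is smooth and flat at the origin.

At $J=J^\mu$, formula (10) gives
$$|v(J;0)|=\Big|\int e^{-itc_\mu\cos(k^\mu\cdot\theta)}d\theta\Big|<1 .$$
So the limit in Lemma 4.3 has modulus less than $|c_J|$. For every canonical form with leading term $G$, it has modulus exactly $|c_J|$. ∎

**Proof of Proposition 3(b).** Fix $\lambda\in K$. By the Szegő limit theorem [GUW1], the two reduced symbols push the area measure forward to the same measure on $\mathbb R$. For a perfect Morse function this measure has bounded density [GUW2, Lemma 2.2].

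Let $q'$ be the reduced symbol of $P'$, and let $x$ be a critical point of $q'$. Consider the area of $\{|q'-q'(x)|<\delta\}$ as $\delta\to0$.

If $x$ is degenerate, then $|q'-q'(x)|\le C(y_1^2+|y_2|^3)$ in suitable coordinates, so the area is at least $c\delta^{5/6}$. If $x$ is a saddle, the area is at least $c\delta\log(1/\delta)$. Both contradict bounded density.

Thus all critical points are nondegenerate extrema. Since the sphere has Euler characteristic two, there are exactly two of them. ∎
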